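\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\shD}{\mathcal{D}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shG}{\mathcal{G}}
\newcommand{\shK}{\mathcal{K}}
\newcommand{\shL}{\mathcal{L}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\foY}{\mathfrak{Y}}
\newcommand{\foa}{\mathfrak{a}}
\newcommand{\fog}{\mathfrak{g}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
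\newcommand{\ext}[1]{{\textstyle\bigwedge^{#1}}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[The $T^1$-lifting theorem without divided powers]
{The $T^1$-lifting theorem without divided powers,
and obstructions for liftable Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{14D15, 14F30, 14J32, 14B12}

\begin{abstract}
A deformation problem with a formal object over a discrete valuation
ring $V$ of characteristic zero is smooth as soon as it has the
$T^1$-lifting property along the truncations of $V$. Strict Calabi--Yau
manifolds that lift to the Witt vectors and have torsion-free middle
crystalline cohomology are unobstructed up to dimension $p+2$. Some bound
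on the dimension is necessary: without one, such manifolds satisfy
Murphy's law. I also determine which complete intersections occur, up to
smooth factors, as deformation rings of strict Calabi--Yau manifolds.
\end{abstract}

\maketitle

\section*{Introduction}

Compact K\"ahler manifolds with trivial canonical class have unobstructed
deformations. This is the Theorem of Bogomolov, Tian and Todorov.
Ran \cite{Ran}, Kawamata \cite{Kawamata} and Fantechi--Manetti \cite{FM}
traced it back to a statement on functors of Artin rings, the
\emph{$T^1$-lifting Theorem}: in characteristic zero, such a functor is
smooth if tangent vectors lift along the maps
$k[T]/(T^{m+1})\ra k[T]/(T^m)$.

Schr\"oer \cite{Schroer} carried this over to a complete discrete valuation
ring $W$ of mixed characteristic and ramification index $e<p$. His theorem
requires an obstruction theory, a formal object over $W$, and two lifting
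conditions, one for the truncations $W_m$ and one for truncated divided
power algebras $W_{m,n}$. He deduced that a manifold $X_0$ with $K_{X_0}=0$
over a perfect field of characteristic $p>0$ is unobstructed if it lifts
to the Witt vectors, has free crystalline cohomology, and has dimension
$d\leq p$.

Ekedahl and Shepherd-Barron \cite{ESB} gave criteria that need no
obstruction theory. They test either on all Artin rings, or on all those
with divided powers, and in the second case the ramification is restricted.
For Calabi--Yau manifolds, they replaced the bound on $d$ by a degeneration
hypothesis on the Hodge--de Rham spectral sequence. Brantner and Taelman
\cite{BT} showed that degeneration and torsion-free crystalline cohomology
suffice, even if no lifting is given. Takamatsu \cite{Takamatsu} and Zou
\cite{Zou} reduced each of these two hypotheses to a single degree.
Examples of Zock \cite{Zock} and Zou show that crystalline torsion must be
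excluded. These results do not decide whether the bound $d\leq p$ in
Schr\"oer's theorem can simply be omitted, because degeneration may fail
for liftable varieties from dimension $p+1$ on \cite{Petrov}.

This paper has two goals: to free the $T^1$-lifting Theorem from its
superfluous hypotheses, and to decide the question on the dimension.

The first result is Theorem \ref{t1}. Let $\Lambda$ be a complete local
noetherian ring contained in a complete discrete valuation ring $V$ of
characteristic zero with the same residue field. Then \emph{a
semihomogeneous cofibered groupoid over $\Lambda$ with finite dimensional
tangent space is smooth if and only if it has a formal object over $V$ and
the $T^1$-lifting property along $V_{m+1}\ra V_m$}. So the divided power
condition, the obstruction theory, and the bound on ramification can all be
dropped. The idea is to use, in place of the variable $T$, a high power of
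the uniformizer.

Next, suppose that $X_0$ lifts to the Witt vectors and that
$H^d_\cris(X_0/W)$ is torsion-free. Corollary \ref{small} shows that
\emph{$X_0$ is unobstructed for $d\leq p+1$ if the lifting has trivial
canonical sheaf, and for $d\leq p+2$ if $X_0$ is a Calabi--Yau manifold in
the strict sense}. No degeneration is assumed. This covers strict
threefolds and fourfolds in every characteristic.

One would like to have this for all $d$, but that is false. By Theorem
\ref{murphy}, \emph{every singularity of finite type over $\FF_p$ occurs, up
to smooth factors, as the deformation space in characteristic $p$ of a
strict Calabi--Yau manifold that lifts to $W$ and has free crystalline
cohomology}. This is Murphy's law in the sense of Vakil \cite{Vakil}.
The same construction gives Theorem \ref{ci}: \emph{a complete intersection
singularity $R$ of finite type over $\ZZ$ is, up to smooth factors, the
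deformation ring of a strict Calabi--Yau manifold if and only if $R[1/p]$ is
regular}. The smallest counterexample obtained here has dimension $O(p^8)$,
and I have not determined the exact threshold.

There are six sections. The first contains elementary facts on systems of
equations. Section 2 treats the $T^1$-lifting Theorem, and Section 3 the
unobstructedness results. In Section 4, I construct vector bundles with
prescribed deformations, and in Section 5 pass to their zero schemes.
The crystalline cohomology of these is computed in the last section.

\section{Power series and incidence equations}

Both smoothness results below rest on the following observation.
The order of a power series is the lowest degree of a nonzero homogeneous
component, and $\partial_i$ stands for $\partial/\partial x_i$.

\begin{lemma}\label{euler}
Let $V$ be a domain of characteristic zero, and
$\Phi\subset V[[x_1,\ldots,x_r]]$ a set of power series without constant
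terms, not all zero. Let $n\geq 1$ be the smallest order occurring in $\Phi$.
Then there are $f\in\Phi$, $\xi\in V^r$ and $0\neq c\in V$ with
$$
\sum_i\xi_i\,(\partial_if)(\xi T)\equiv cT^{n-1}\pmod{T^n}.
$$
\end{lemma}

\begin{proof}
Choose $f$ of order $n$, with initial form $f_n$. Since $V$ is infinite,
there is a $\xi$ with $f_n(\xi)\neq0$. By Euler's formula, $c=nf_n(\xi)$ works.
\end{proof}

For the rest of the section, $k$ is a perfect field of characteristic $p>0$
and $W=W(k)$. Two complete local algebras are \emph{stably isomorphic} if they
become isomorphic after adjoining finitely many power series variables to
each. The next lemma is an instance of the finite determinacy theorems of
Tougeron and Elkik \cite{Elkik}.

\begin{lemma}\label{determinacy}
Let $f=(f_1,\ldots,f_c)$ be a regular sequence in $P=W[[x_1,\ldots,x_n]]$,
and $R=P/(f)$. If $R[1/p]$ is regular, there is a power $q>1$ of $p$ such that
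$P[[y]]/(f+qg)\simeq R[[y]]$ for each finite set of variables $y$ and each
$g\in P[[y]]^c$.
\end{lemma}

\begin{proof}
The residue fields at maximal ideals of $R[1/p]$ are finite over $W[1/p]$,
so the Jacobian matrix $J$ of $f$ has rank $c$ at these points. Hence
$JB=p^a+\sum f_lC_l$ for some $a\geq0$ and some matrices $B,C_l$ over $P$.
For $v\in P[[y]]^c$, Taylor's formula gives
$$
f(x+p^{a+1}Bv)=U(v)f+p^{2a+1}\bigl(v+pQ(v)\bigr).
$$
Here $U(v)=1+p^{a+1}(C_1v,\ldots,C_cv)$ is an invertible matrix, and $Q$ is a
$p$-adically convergent power series with coefficients in $P^c$. The map
$v\mapsto U(v)g-pQ(v)$ is a $p$-adic contraction. For its fixed point $v$,
the substitution $x\mapsto x+p^{a+1}Bv$ sends $f$ to $U(v)(f+p^{2a+1}g)$.
It is an automorphism of $P[[y]]$, being the identity modulo $p$.
\end{proof}

We also need a normal form for equations. By a \emph{layered poset} I mean a
finite poset $\Pi=\Pi_0\sqcup\Pi_1\sqcup\Pi_2$ such that $v<w$ forces $w$ to
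lie in a higher layer than $v$, the layers $\Pi_0,\Pi_2$ are nonempty, and
$j<i$ for all $j\in\Pi_0$, $i\in\Pi_2$. For $e\in\Pi_1$, take a variable
$a_{ej}$ for each $j<e$ and a variable $b_{ie}$ for each $i>e$. Set
$$
F_{ij}=\sum_{j<e<i}b_{ie}a_{ej},\qquad j\in\Pi_0,\ i\in\Pi_2.
$$
Given $z\in k^n$, write $W[[x]]_z$ for the completion of
$W[x_1,\ldots,x_n]$ at $z$. A \emph{singularity of finite type over $\ZZ$} is
a ring $R=W[[x]]_z/(f_1,\ldots,f_c)$, where the $f_l\in\ZZ[x]$ vanish at $z$.
The following is a variant of Mn\"ev's Universality Theorem (see
\cite{Vakil}) that keeps track of the number of equations. As usual, the proof
uses von Staudt's constructions.

\begin{proposition}\label{mnev}
For such a ring $R$, there is a layered poset $\Pi$ and a $k$-valued zero $z'$
of the $F_{ij}$ with
$W[[a,b]]_{z'}/(F_{ij})\simeq R[[t_1,\ldots,t_\nu]]$ for some $\nu$. If
$f_1,\ldots,f_c$ is a regular sequence, one may arrange that the $F_{ij}$ form
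a regular sequence.
\end{proposition}

\begin{proof}
Apart from the $c$ given equations, we shall only introduce equations that
can be solved for new variables. So the last assertion will follow by counting
dimensions.

Set $x_0=1$. Introducing variables for the intermediate results in the
computation of the $f_l$, and making copies of a variable by negating it twice,
we may assume that each equation is either $\sum_{l\in L}x_l=0$ with
$\emptyset\neq L\subset\{0,\ldots,n\}$, or $x_\gamma=x_\alpha x_\beta$ with
$0,\alpha,\beta,\gamma$ distinct.

We now consider vectors and linear forms in $(n+1)$-space, regard all their
coordinates as variables, and impose incidences between them. Begin with
$n+2$ arbitrary deformations of the linear forms $e_0^*,\ldots,e_n^*$ and
$\sigma=\sum e_l^*$. They determine a system of linear coordinates in which
they equal these forms up to units, and we use it throughout. Add an
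unconstrained vector $s$ near $(1,z)$, and write it as a unit times
$(1,x_1,\ldots,x_n)$.

If a new vector or form is required to be incident with $n$ earlier ones that
are independent over $k$, these incidences can be solved for $n$ of its
coordinates, and determine it up to a unit. In this way we successively
construct the entries on the left from those on the right:
$$
\begin{array}{l|l}
e_\alpha & e_l^*\ (l\neq\alpha)\\
e_\alpha-e_\beta & \sigma,\ e_l^*\ (l\neq\alpha,\beta)\\
\sum_{l\in L}e_l^* & e_{\min L}-e_l\ (l\in L,\ l\neq\min L),\ e_l\ (l\notin L)\\
e_\alpha^*-x_\alpha e_0^* & s,\ e_l\ (l\neq0,\alpha)\\
e_0+x_\alpha e_\alpha & \text{preceding entry},\ e_l^*\ (l\neq0,\alpha)\\
e_\alpha^*+e_\gamma^*-x_\alpha(e_0^*+e_\beta^*) &
 \text{preceding entry},\ e_0-e_\beta,\ e_\alpha-e_\gamma,\
 e_l\ (l\neq0,\alpha,\beta,\gamma)\\
e_\beta+x_\alpha e_\gamma & \text{preceding entry},\ e_l^*\ (l\neq\beta,\gamma)\\
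e_\gamma^*-x_\alpha e_\beta^* & \text{preceding entry},\ e_l\ (l\neq\beta,\gamma).
\end{array}
$$
For each given equation, construct a form as in the third or the last row.
The equation then says that this form is incident with $s$.

Let $\Pi_0$ be the set of vectors and $\Pi_2$ the set of forms used. Put into
$\Pi_1$ the $n+1$ coordinate indices, each comparable with all of $\Pi_0$ and
$\Pi_2$. For each pair $(i,j)$ on which no incidence was imposed, add one more
element $e\in\Pi_1$, comparable with $i$ and $j$ only. At the closed point, give
$b_{ie}$ the value $1$ and $a_{ej}$ the value making $F_{ij}$ vanish. For these
pairs, $F_{ij}=0$ can be solved for $a_{ej}$. For the other pairs, it is the
imposed incidence.
\end{proof}

\section{The $T^1$-lifting criterion over a discrete valuation ring}

Let $\Lambda$ be a complete local noetherian ring with arbitrary residue field
$k$, and $(\Art/\Lambda)$ the category of local Artin $\Lambda$-algebras with
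residue field $k$. Fix a semihomogeneous cofibered groupoid
$\shG\ra(\Art/\Lambda)$ in the sense of Rim \cite{Rim}, whose fiber over $k$ is
punctual, with object $X_0$. For an object $X$ over $A$, let $T^1(X/A)$ be the
set of isomorphism classes of morphisms $Y\ra X$ over $A[\epsilon]\ra A$, where
$\epsilon^2=0$. We assume that $r=\dim_kT^1(X_0/k)$ is finite.

\begin{theorem}\label{t1}
Let $V$ be a complete discrete valuation ring of characteristic zero with
uniformizer $u$, and $\Lambda\ra V$ an injective local map that is bijective on
residue fields. Set $V_m=V/(u^m)$. Then the following are equivalent:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The groupoid $\shG$ is smooth.
\item There is a formal object over $V$, and for each morphism $X\ra X'$ over
$V_{m+1}\ra V_m$, $m>0$, the map $T^1(X/V_{m+1})\ra T^1(X'/V_m)$ is surjective.
\item There is a formal object $\foY$ over $V$ and an integer $s>0$ such that
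$T^1(X/V_m)\ra T^1(X_0/k)$ is surjective for all $m\geq s$ and all $X$ over $V_m$
that become isomorphic to $\foY$ over $V_s$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose (i) holds. Then there is a formal object over $V$. By semihomogeneity,
$X$ and a given element of $T^1(X'/V_m)$ come from an object over
$V_{m+1}\times_{V_m}V_m[\epsilon]$, which lifts to $V_{m+1}[\epsilon]$. This gives
(ii). Composing surjections, we see that (ii) implies (iii).

Suppose (iii) holds. By Schlessinger's theorem \cite{Rim}, the functor $[\shG]$
of isomorphism classes has a hull $R=\Lambda[[x_1,\ldots,x_r]]/I$. So
$h_R\ra[\shG]$ is smooth and induces a bijection
$k^r=\Der_\Lambda(R,k)\ra T^1(X_0/k)$. We have to show $I=0$.

We start with a remark on tangent lifting, as in \cite{ESB}. Let $X$ be induced
by $\phi\colon R\ra A$, and suppose that $T^1(X/A)\ra T^1(X_0/k)$ is surjective.
Each extension of $X$ to $A[\epsilon]$ is isomorphic to an object induced by a
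lifting $R\ra A[\epsilon]$ of $\phi$. Hence the submodule
$\Der_\Lambda(R,A)\subset A^r$ maps onto $k^r$, and equals $A^r$ by Nakayama's
Lemma. In other words,
\begin{equation}\label{jacobi}
\phi(\partial_if)=0\qquad\text{for all $f\in I$ and all $i$.}
\end{equation}

The isomorphism classes of the truncations of $\foY$ are induced by a map
$R\ra V$, say $x\mapsto a\in uV^r$. Assume $I\neq0$. The series
$f(a+x)\in V[[x]]$, $f\in I$, have no constant terms. They are not all zero,
because $\Lambda\ra V$ is injective and translation by $a$ is an automorphism.
Apply Lemma \ref{euler} to them, obtaining $n,f,\xi,c$. Choose $j\geq s$ with
$c\notin u^jV$. Since all these series have order at least $n$, the substitution
$x\mapsto a+u^j\xi$ defines a map $\phi\colon R\ra V_{jn}$. The induced object
agrees with $\foY$ over $V_j$, so (\ref{jacobi}) holds. But
$$
\sum_i\xi_i\,\phi(\partial_if)=cu^{j(n-1)}\neq0\quad\text{in }V_{jn},
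$$
a contradiction.
\end{proof}

\begin{remark}
For $\Lambda=k$ of characteristic zero and $V=k[[T]]$, this is the classical
$T^1$-lifting Theorem. For $\Lambda=V$ of mixed characteristic it contains the
$T^1$-lifting Theorem of \cite{Schroer}, Section 3, and uses only the first of
the two lifting conditions imposed there.
\end{remark}

\begin{example}
The hypotheses on $V$ cannot be weakened. If $V$ has characteristic $p$, then the
functor prorepresented by $\Lambda[[x]]/(x^p)$ satisfies (ii) and is not smooth.
If $\Lambda\ra V$ has a kernel $\mathfrak p\neq0$, the same holds for
$\Lambda/\mathfrak p$. For $\Lambda=V$, the rings $V_m$ show that the formal object
is needed.
\end{example}

\section{Calabi--Yau manifolds of dimension at most $p+2$}

Let $k$ be perfect of characteristic $p>0$, and $W=W(k)$, $K=W[1/p]$. Let $X_0$ be
a smooth proper geometrically connected $k$-scheme of dimension $d$ with trivial
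canonical sheaf. Its \emph{deformation ring} $R$ is the base of the semiuniversal
deformation over $W$, and $X_0$ is \emph{unobstructed} if $R$ is a power series
ring over $W$. We call $X_0$ a \emph{strict Calabi--Yau manifold} if moreover it is
projective, $d\geq3$, and $H^j(X_0,\O_{X_0})=0$ for $0<j<d$.

Suppose $\foY$ is a formal deformation of $X_0$ over $W$. In place of the
Deligne--Illusie Theorem, we use the Sen operator of Drinfeld and Bhatt--Lurie
(\cite{BL}, Section 4.7; see also \cite{Petrov}). The statement we need is this.
The diffracted Hodge cohomology of $\foY$ is a perfect complex $C$ of $W$-modules,
such that $C\otimes^Lk$ computes $H^*_\dR(X_0/k)$ up to Frobenius twist. It has a
finite increasing filtration with graded pieces $R\Gamma(\foY,\Omega^i)[-i]$, and
a filtered endomorphism acting as $-i$ on the $i$-th piece.

The factorial bounds below resemble those of Gao and Liu \cite{GaoLiu} for
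crystalline lattices. Factorials of negative numbers are to be read as $1$.

\begin{lemma}\label{sen}
Suppose $H^d_\cris(X_0/W)$ is free, of rank $b_d$. Then:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item We have $\sum_{i+j=d}\rank H^j(\foY,\Omega^i)=b_d$.
\item The torsion of $H^d(\foY,\O)$ is annihilated by $(d-1)!$.
\item The torsion of $H^{d-1}(\foY,\Omega^1)$ is annihilated by $(d-2)!$, and by
$(d-3)!$ if $H^0(\foY,\Omega^{d-1})=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the spectral sequence $E_2^{j,i}=H^j(\foY,\Omega^i)\Rightarrow H^{i+j}(C)$, the
differential $E_r^{j,i}\ra E_r^{j+r,i-r+1}$ commutes with the Sen operator, so it is
annihilated by $r-1$. Hence the rank of $H^d(C)$ is the sum in (i). This sum is at
least $b_d$, by the Hodge--de Rham spectral sequence of $\foY$. By Poincar\'e
duality, $H^{d+1}_\cris(X_0/W)$ is torsion-free as well. Thus
$$
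\dim H^d(C)\otimes k\leq\dim H^d_\dR(X_0/k)=b_d.
$$
So $H^d(C)$ is free of rank $b_d$, and (i) holds.

The module $H^d(C)$ contains an extension of $E_\infty^{d-1,1}$ by $E_\infty^{d,0}$.
It splits, because the Sen operator acts on the two terms as $-1$ and $0$. Hence both
terms are torsion-free. No nonzero differentials leave these two positions, so the
torsion of the $E_2$-terms lies in the kernels of the surjections $E_2\ra E_\infty$.
These kernels are filtered by the images of the incoming differentials. For $(d,0)$
these have $2\leq r\leq d$. For $(d-1,1)$ they have $2\leq r\leq d-1$, and the last
one starts in a submodule of $H^0(\foY,\Omega^{d-1})$.
\end{proof}

\begin{theorem}\label{torsion}
Suppose $H^d_\cris(X_0/W)$ is torsion-free, and $\foY$ is a formal deformation over
$W$ with trivial canonical sheaf. Then the torsion of $H^2(\foY,\Theta)$ is
annihilated by $(d-2)!$, and by $(d-3)!$ if $H^0(\foY,\Theta)=0$. It vanishes if and
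only if $X_0$ is unobstructed.
\end{theorem}

\begin{proof}
We have $\Theta\simeq\Omega^{d-1}$, and by Serre duality the torsion of
$H^2(\foY,\Theta)$ is dual to that of $H^{d-1}(\foY,\Omega^1)$. So the bounds follow
from Lemma \ref{sen}. The torsion vanishes if and only if
$H^1(\foY,\Theta)\ra H^1(X_0,\Theta)$ is surjective, which holds if $R$ is smooth.

Conversely, suppose this map is surjective. Let $R\ra A\ra A'$ be maps of complete
local noetherian $W$-algebras with residue field $k$, the second one surjective, and
let $X,X'$ be the induced formal deformations. Versality, applied to
$A[\epsilon]\ra A\times_{A'}A'[\epsilon]$, shows that
\begin{equation}\label{versal}
\Der_W(R,A)\lra\Der_W(R,A')\times_{H^1(X',\Theta)}H^1(X,\Theta)
\end{equation}
is surjective. Write $R=W[[x_1,\ldots,x_r]]/I$ with $r$ minimal, such that $\foY$ is
given by $x=0$. From (\ref{versal}) for $W\ra k$ and Nakayama's Lemma we get
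$\Der_W(R,W)=W^r$. Assume $I\neq0$, take $n,f,\xi$ as in Lemma \ref{euler}, and let $X$
be the formal deformation over $A=W[T]/(T^n)$ given by $x\mapsto\xi T$.

I claim that $H^1(X,\Theta)\ra H^1(\foY,\Theta)$ is surjective after inverting $p$. We
use Deligne's length argument \cite{Deligne}. The divided power algebra
$B=W\langle T\rangle/(\gamma^n(T),\gamma^{n+1}(T),\ldots)$ contains $A$, and
$B_K=A_K$. By \cite{BO}, Corollary 7.4 and Theorem 7.8, applied to the rings $B/p^mB$,
$$
R\Gamma_\dR(X/A)\otimes^L_AB\simeq R\Gamma_\cris(X_0/W)\otimes^L_WB.
$$
Hence $H^d_\dR(X/A)_K$ has dimension $nb_d$ over $K$. Represent
$R\Gamma(X,\Omega^i)_K$ by a minimal complex of free $A_K$-modules. Its $j$-th term has
rank $h^{ij}=\rank H^j(\foY,\Omega^i)$. With Lemma \ref{sen} (i), we obtain
$$
nb_d\leq\sum_{i+j=d}\dim_KH^j(X,\Omega^i)_K\leq n\sum_{i+j=d}h^{ij}=nb_d.
$$
So for $i+j=d$ the differentials entering and leaving the $j$-th term vanish, and
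$H^j(X,\Omega^i)_K\ra H^j(\foY,\Omega^i)_K$ is surjective. The case $j=0$ yields a
$d$-form on $X$ restricting to a power of $p$ times a volume form on $\foY$. It
identifies $\Theta$ with $\Omega^{d-1}$ after inverting $p$. Now the case $j=1$ gives
the claim.

By (\ref{versal}) for $A\ra W$, the submodule $\Der_W(R,A)_K\subset A_K^r$ maps onto
$K^r$, so it equals $A_K^r$. Thus all $(\partial_if)(\xi T)$ vanish in $A_K$,
contradicting Lemma \ref{euler}.
\end{proof}

\begin{corollary}\label{small}
Suppose $X_0$ has a formal deformation $\foY$ over $W$, and $H^d_\cris(X_0/W)$ is
torsion-free. Then $X_0$ is unobstructed in each of the following cases:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $d\leq p$.
\item $d\leq p+1$ and $\omega_\foY$ is trivial, as happens if $H^1(X_0,\O_{X_0})=0$.
\item $d\leq p+2$ and $X_0$ is a strict Calabi--Yau manifold.
\end{enumerate}
\end{corollary}

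\begin{proof}
In case (ii), $(d-2)!$ is a unit and Theorem \ref{torsion} applies. In case (i),
$H^d(\foY,\O)$ is torsion-free by Lemma \ref{sen}. Dually, so is
$H^1(\foY,\omega_\foY)$. Hence the volume form lifts, and we are in case (ii). In case
(iii), $\omega_\foY$ is trivial, and $\foY$ is the completion of a projective scheme
because $H^2(X_0,\O_{X_0})=0$. The generic fiber has $h^{d-1}(\O)=0$, hence
$h^0(\Omega^{d-1})=0$ by Hodge symmetry. So $H^0(\foY,\Theta)=0$, and $(d-3)!$ is a unit.
\end{proof}

Case (i) is known; for schemes it contains \cite{Schroer}, Theorem 4.1.

\section{Vector bundles with prescribed deformations}

From now on, $k$ is algebraically closed. Fix a power $q>1$ of $p$ and a layered poset
$\Pi$. Let $Z$ be the affine $W$-scheme with coordinates
$a_{ej},b_{ie},y_{ij},y'_{ij}$ and equations
$$
F_{ij}=q(y_{ij}-y'_{ij}),\qquad j\in\Pi_0,\ i\in\Pi_2.
$$
Our aim is a versal family of vector bundles with base $Z$.

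Let $G$ be the Grassmannian of rank two quotients $Q$ of $W^N$, with $\O(1)=\det Q$.
On the flag scheme $\PP(Q)$ we have the tautological sequence
$0\ra L_2\ra Q\ra L_1\ra0$. The map $\PP(Q)\ra\PP^{N-1}$ given by $L_1$ is the
$\PP^{N-2}$-bundle attached to $\Omega^1(1)$, with tautological quotient $L_2$. Set
$$
U_0=\Sym^qQ,\qquad U_1=\Sym^{q-2}Q\otimes\det Q.
$$

\begin{lemma}\label{block}
Suppose $N\geq q+2$. Then $\RHom(U_i,U_i)=W$ and $\RHom(U_1,U_0)=0$, and
$\RHom(U_0,U_1)$ is the complex $W\stackrel{q}{\ra}W$ in degrees $0,1$.
\end{lemma}

\begin{proof}
The bundle $U_i$ is the derived direct image of $L_1^{q-i}L_2^i$. So
$\RHom(U_j,U_i)$ is the cohomology of $U_j^\vee\otimes L_1^{q-i}L_2^i$ on $\PP(Q)$.
This bundle is filtered by the powers $L^c$ of $L=L_1^{-1}L_2$ with
$i+j-q\leq c\leq i-j$, each occurring once. Projecting to $\PP^{N-1}$, we see that
$R\Gamma(L^c)=0$ for $2-N\leq c<0$, that $R\Gamma(L^0)=W$, and that
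$R\Gamma(L)=R\Gamma(\PP^{N-1},\Omega^1)=W[-1]$.

It remains to compute, for $(j,i)=(0,1)$, the boundary map $H^0(\O)\ra H^1(L)$. Up to
sign, it is the class of the extension of $L_1^q$ by $L_1^{q-1}L_2$ that is a quotient
of $\Sym^qQ$. The formula $(e_1+\lambda e_2)^q=e_1^q+q\lambda e_1^{q-1}e_2+\ldots$ shows
that this is $q$ times the class of $Q$. The latter generates $H^1(L)$, because the
tautological sequence does not split on the fibers of $\PP(Q)\ra G$ in characteristic
$p$.
\end{proof}

To encode the order relation, we use blowing-ups. Let $B$ be the blowing-up of a
projective space along a linear subspace of codimension $c\geq2$, with hyperplane class
$H$ and exceptional divisor $D$. This is a toric scheme whose nef cone is spanned by
$H$ and $H-D$. We have $-K_B=(\dim B+1)H-(c-1)D$, dimensions being taken over $W$, and
\begin{equation}\label{blowup}
R\Gamma(B,\O(-D))=0,\qquad R\Gamma(B,\O)=R\Gamma(B,\O(D))=W.
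\end{equation}

For $v$ in $\Pi_0$, $\Pi_1$, $\Pi_2$, let $U_v$ denote the bundle $U_0\boxtimes U_0$,
$U_1\boxtimes U_0$, $U_1\boxtimes U_1$ on $G\times G$, respectively. Its rank does not
depend on $N$. We fix the numbers
$$
\rho=\sum_{v\in\Pi}\rank U_v,\qquad c_w=\sum_{v\geq w}\rank U_v,\qquad
h=6p^4,\qquad N=\rho h+\rho q/2.
$$
Here $\rho q/2$ is an integer, namely the degree of $\bigoplus U_v$ on each factor $G$.
For $w\in\Pi$, let $B_w$ be the blowing-up of $\PP^{2\rho h-1}$ along a linear subspace
of codimension $\rho h-c_w+1$. Set
$$
S'=G\times G\times\prod_wB_w,\qquad S=S'\times\PP^\ell,\qquad\ell=\rho h_0-1,
$$
where $h_0$ is the smallest even integer $\geq\dim S'$. If necessary, we put one more
factor $B_w$, with $w\notin\Pi$ and $c_w=0$, into $S'$, so that
$$
d=\dim S-\rho\quad\text{is even.}
$$
Let $\shL$ be the exterior product of $\O(h)$ on both factors $G$, of $\O(2hH_w-hD_w)$
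on each $B_w$, and of $\O(h_0)$ on $\PP^\ell$. Define
$$
E_v=U_v\otimes\O\Bigl(\sum_{w\leq v}D_w\Bigr)\otimes\shL,\qquad
E=\bigoplus_{v\in\Pi}E_v.
$$
The numbers were chosen so that $E$ has rank $\rho$ and $\det E=\omega_S^{-1}$.

\begin{proposition}\label{bundle}
There is a vector bundle on $S\times Z$, filtered with graded pieces $E_v$, that is
versal at each $z\in Z(k)$. That is, the formal completion $\widehat Z$ at $z$ maps
smoothly to the groupoid of deformations of the fiber at $z$.
\end{proposition}

\begin{proof}
We follow the method of Goldman and Millson \cite{GM}. Cover $S$ by products of affine
open subsets of the factors, and let $C$ be the differential graded algebra of all
\v Cech cochains with values in $\mathcal{E}nd(E)$. For $\tau\in C^1$ strictly
triangular, the equation $\dd\tau+\tau^2=0$ says that $1+\tau$ is a gluing cocycle.

By Lemma \ref{block}, there are cochains $\eta,\alpha$ of degrees $0,1$ with values in
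$\mathcal{H}om(U_0,U_1)$, with $\dd\eta=q\alpha$, such that $W\eta\ra W\alpha$ maps
quasi-isomorphically to the \v Cech complex. Let $\eta_1,\alpha_1$ and
$\eta_2,\alpha_2$ be their pullbacks from the two factors $G$. Multiplying with the
canonical sections of the $\O(D_w)$, we get the following cochains with values in
$\mathcal{H}om(E_v,E_{v'})$ for $v\leq v'$:
$$
\begin{array}{ll}
1 & \text{if }v=v',\\
\eta_1,\ \alpha_1 & \text{if }v\in\Pi_0,\ v'\in\Pi_1,\\
\eta_2,\ \alpha_2 & \text{if }v\in\Pi_1,\ v'\in\Pi_2,\\
\eta_2\eta_1,\ \alpha_2\eta_1,\ \eta_2\alpha_1,\ \alpha_2\alpha_1
 & \text{if }v\in\Pi_0,\ v'\in\Pi_2.
\end{array}
$$
The free $W$-module $\foa$ on all these cochains is a differential graded algebra mapping
to $C$. By (\ref{blowup}), $\RHom(E_v,E_{v'})=0$ unless $v\leq v'$. So Lemma \ref{block}
and the K\"unneth formula show that $\foa\ra C$ is a quasi-isomorphism of flat complexes.
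The general element of $\foa^1$ is
$$
\tau=\sum a_{ej}\alpha_1+\sum b_{ie}\alpha_2+
\sum(y_{ij}\alpha_2\eta_1+y'_{ij}\eta_2\alpha_1),
$$
and $\dd\tau+\tau^2=\sum\bigl(F_{ij}-q(y_{ij}-y'_{ij})\bigr)\alpha_2\alpha_1$. Hence
$1+\tau$ defines a filtered bundle $\shE_\tau$ on $S\times Z$.

Let $\tau_0\in\foa^1\otimes k$ correspond to $z$, and $\delta=\dd+[\tau_0,\ ]$. The map
$\foa\otimes k\ra C\otimes k$ is also a quasi-isomorphism for $\delta$, as one sees by
filtering by the difference of layers. Let $A'\ra A$ be a small extension with kernel
$k\epsilon$, let $\tau\in\widehat Z(A)$, and let $\shE'$ be a deformation of $\shE_\tau$
over $A'$. Lifting the local identifications with $E$, we describe $\shE'$ by a cocycle
$1+\sigma$, where $\sigma\in C^1\otimes A'$ lifts $\tau$. Choose any lifting
$\tau'\in\foa^1\otimes A'$ of $\tau$, and write
$$
\dd\tau'+\tau'^2=\epsilon o,\qquad\sigma=\tau'+\epsilon c.
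$$
Then $o=-\delta c$ in $C\otimes k$. By injectivity on $H^2$, we have $o=-\delta c'$ for
some $c'\in\foa^1\otimes k$. By surjectivity on $H^1$, we may choose $c'$ so that $c-c'$
is a coboundary. Then $\tau'+\epsilon c'$ lies in $\widehat Z(A')$, and its bundle is
isomorphic to $\shE'$ as a deformation of $\shE_\tau$.
\end{proof}

\section{Obstructed Calabi--Yau manifolds}

Fix $z\in Z(k)$. We now write $S$, $S'$, $G$ for the closed fibers of the schemes above,
and $\shE$ for the bundle on $S$ corresponding to $z$.

Each $E_v$ is the product of a globally generated bundle and a very ample invertible sheaf,
so its sections generate the first order jets at each point. It has no higher cohomology,
by Kempf's Vanishing Theorem and the vanishing for nef divisors on toric varieties. Hence
$\shE$ has both properties as well. At a given point, the sections that vanish and have
nonsurjective differential therefore have codimension $\dim S+1$. So the zero scheme $X_0$
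of a general section $s\in H^0(S,\shE)$ is smooth of codimension $\rho$.

\begin{proposition}\label{zero}
The scheme $X_0$ is a strict Calabi--Yau manifold of dimension $d$, and its deformation
ring is stably isomorphic to $\widehat\O_{Z,z}$.
\end{proposition}

\begin{proof}
By adjunction, $\omega_{X_0}$ is trivial. The bundle $\ext{i}\shE^\vee$ is filtered by
exterior products whose factor on $\PP^\ell$ is $\O(-ih_0)$. Since $\ell+1=\rho h_0$, we
infer:
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item $\ext{i}\shE^\vee$ has no cohomology for $0<i<\rho$.
\item $\shE\otimes\ext{i}\shE^\vee$ has no cohomology for $2\leq i\leq\rho$.
\item $\Theta_S\otimes\ext{i}\shE^\vee$ has no cohomology in degrees $<\ell-1$ for
$1\leq i\leq\rho$.
\end{enumerate}
By (a) and the Koszul resolution, $H^j(X_0,\O_{X_0})$ is $k$ for $j=0,d$ and zero
otherwise. By (c) and $H^1(S,\Theta_S)=0$, we have $H^1(X_0,\Theta_S|_{X_0})=0$.

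Let $\widetilde Z$ be the formal scheme of pairs consisting of a point $\tau$ of
$\widehat Z$ and a section of $\shE_\tau$ lifting $s$. It is smooth over $\widehat Z$,
because $\shE$ has no higher cohomology. Taking zero schemes maps $\widetilde Z$ to the
deformations of $X_0$, and it suffices to show that this map is smooth.

So let $A'\ra A$ be a small extension with kernel $k\epsilon$, let
$(\tau,s_A)\in\widetilde Z(A)$ have zero scheme $X$, and let $X'$ be a deformation of $X$
over $A'$. The embedding of $X$ extends to $X'\subset S_{A'}$, since
$H^1(X_0,\Theta_S|_{X_0})=0$. Consider the liftings of the pair $(\shE_\tau,s_A)$ with zero
scheme $X'$. They exist locally on $S$: lift the components of $s_A$ to the ideal of $X'$.
Two such local sections differ by $\epsilon t$, where $t$ is a local section of $\shE$
vanishing on $X_0$. Locally $t=\varphi(s)$ for an endomorphism $\varphi$ of $\shE$, and
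$1+\epsilon\varphi$ is an isomorphism between the two liftings. The automorphisms of a
lifting are given by the $\varphi$ with $\varphi(s)=0$.

The liftings thus form a gerbe banded by $\shE\otimes\shK$, where $\shK$ is the kernel of
$s\colon\shE^\vee\ra\O_S$. By (b) and the Koszul resolution, $H^2(S,\shE\otimes\shK)=0$.
Hence there is a global lifting. By Proposition \ref{bundle}, it comes from a point of
$\widetilde Z(A')$ over $(\tau,s_A)$.
\end{proof}

\begin{theorem}\label{ci}
Let $k$ be algebraically closed of characteristic $p>0$, and $R$ a singularity of finite
type over $\ZZ$ that is a complete intersection. Then $R$ is stably isomorphic to the
deformation ring of a strict Calabi--Yau manifold over $k$ if and only if $R[1/p]$ is
regular.
\end{theorem}

\begin{proof}
The rings involved are excellent, so regularity of $R[1/p]$ is invariant under stable
isomorphism. Suppose it holds. Discarding superfluous equations, we may assume that $R$ is
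defined by a regular sequence of integral polynomials. Take $\Pi$ and $z'$ from Proposition
\ref{mnev}, and $q$ from Lemma \ref{determinacy} for the regular sequence $(F_{ij})$. Let
$z\in Z(k)$ be the point over $z'$ with $y=y'=0$. Then $\widehat\O_{Z,z}$ is a power series
ring over $R$, and Proposition \ref{zero} applies.

Conversely, embed a strict Calabi--Yau manifold $X_0$ into a projective space $\PP$ with
$H^1(X_0,\O(1))=0$. The Euler sequence gives $H^1(X_0,\Theta_\PP|_{X_0})=0$, so the
deformation ring is stably isomorphic to the completed local ring of the Hilbert scheme of
$\PP_W$. Over an open neighborhood of this point, all fibers $X$ are smooth with
$H^1(X,\Theta_\PP|_X)=0$. Shrinking it, we may assume that they have trivial canonical sheaf,
because $H^1(X_0,\omega_{X_0})=0$. By the Bogomolov--Tian--Todorov Theorem, the generic fiber
of this neighborhood is smooth. Now use excellence again.
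\end{proof}

\begin{example}
The rings $W[[x,y]]/(xy-p^n)$ and $W[[x]]/(x^e-p)$ occur, whereas $W[[x,y]]/(xy)$ does not.
The manifold attached to $x^e-p$ lifts to a finite extension $V$ of the discrete valuation
ring $W$ if and only if $V$ contains an $e$-th root of $p$.
\end{example}

\section{Freeness of crystalline cohomology}

In this section $q=p$. I shall show that the manifold $X_0$ of Proposition \ref{zero} then has
free crystalline cohomology. The proof needs a vanishing theorem of Nakano type for the
symmetric powers of $\shE$. We establish it in weights $m<\rho$ and $m\geq p\rho$, and the
Cartier isomorphism bridges the gap.

We identify finite dimensional representations $M$ of $\GL_2$ over $k$ with the bundles on $G$
that they associate to $Q$. Let $\min(M)$ be the smallest coordinate of a weight
$\mu=(\mu_1,\mu_2)$ of $M$, and call the largest $|\mu_1-\mu_2|$ the \emph{width} of $M$.
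A representation is \emph{good} if it is filtered by modules
$\nabla(\mu)=\Sym^{\mu_1-\mu_2}Q\otimes(\det Q)^{\mu_2}$. Good modules are stable under direct
summands, tensor products, and cokernels of injections (\cite{Jantzen}, Chapter II.4). Moreover,
\begin{equation}\label{kempf}
H^j(G,M)=0\quad\text{for $j>0$, if $M$ is good and $\min(M)\geq2-N$.}
\end{equation}
Indeed, $\nabla(\mu)$ has the cohomology of $L_1^{\mu_1}L_2^{\mu_2}$. Use Kempf's Theorem for
$\mu_2\geq0$, and the projection to $\PP^{N-1}$ for $\mu_2<0$.

Let $\St=\Sym^{p-1}Q$ be the Steinberg module. It is self-dual up to a power of $\det Q$. Say
that $M$ is \emph{$\St$-good} if $M\otimes\St$ is good; this condition was studied by Andersen
\cite{Andersen}. It is stable under direct summands and cokernels of injections.

\begin{lemma}\label{steinberg}
Modules of width $\leq p$ are $\St$-good, and so are tensor products of $\St$-good modules. If
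$U,U'$ are among $U_0,U_1,U_0^\vee,U_1^\vee$, then $\Sym^n(U\boxtimes U')$ is filtered by
exterior products of $\St$-good modules.
\end{lemma}

\begin{proof}
The module $M\otimes\St$ is the space of sections of the homogeneous bundle $M\otimes\O(p-1)$ on
the flag variety $\PP^1$ of $\GL_2$. If $M$ has width $\leq p$, this bundle is filtered by
homogeneous line bundles of degree $\geq-1$, so $M\otimes\St$ is good. If $M,M'$ are $\St$-good,
then $M\otimes M'\otimes\St$ is a direct summand of the good module
$(M\otimes\St)\otimes\St^\vee\otimes(M'\otimes\St)$.

Now $U$ has width $\leq p$ and rank $\leq p+1$. For $i<p$, the module $\ext{i}U$ is a direct
summand of $U^{\otimes i}$. For $i\geq p$ it has width $\leq p$. So all $\ext{i}U$ are $\St$-good.
Each Schur module of $U$ has a finite left resolution by sums of tensor products of exterior
powers \cite{AB}, hence is $\St$-good. Finally, by the Cauchy formula \cite{ABW},
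$\Sym^n(U\boxtimes U')$ is filtered by exterior products of Schur modules of $U$ and $U'$.
\end{proof}

\begin{lemma}\label{grassmann}
Let $c\geq0$ be an integer, and $M$ an $\St$-good module of width $\leq2c$ with
$\min(M)\geq(p-2)N+2p^2(c+1)$. Then $H^j(G,M\otimes\ext{a}\Theta_G)=0$ for all $j>a\geq0$.
\end{lemma}

\begin{proof}
We proceed in three steps.

\emph{Step 1: Each module of width $\leq2c$ with $\min\geq2-N$ has $H^j=0$ for $j>c$.}
We may assume that it is simple. It then embeds into some $\nabla(\mu)$ with the same width and
minimum. The cokernel has width $\leq2c-2$, and is zero for $c=0$. Conclude by (\ref{kempf}) and
induction on $c$.

Set $\vartheta=p(p-1)/2$, so that $\det\St=\O(\vartheta)$, and $w_0=(p-2)(N-2)+\vartheta$.

\emph{Step 2: Let $j>0$. Each $\St$-good module $M'$ of width $\leq2c$ with
$\min(M')\geq w_0+\vartheta\max(c+1-j,0)$ has $H^j(G,M')=0$.}
We use descending induction on $j$, the case $j>c$ being Step 1. Let $\nu$ be the smallest integer
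with $\nu p>2N-4=\dim G$. A general section of the globally generated bundle $\St^{\oplus\nu}$ has
no zero. By its Koszul complex, it suffices to show
$$
H^{j+i-1}\bigl(G,M'\otimes\ext{i_1}\St^\vee\otimes\ldots\otimes\ext{i_\nu}\St^\vee\bigr)=0,
\qquad i=i_1+\ldots+i_\nu>0.
$$
These modules have minimum at least $w_0-\nu\vartheta\geq2-N$. If $0<i_t<p$ for some $t$, the
module is, up to a power of $\det Q$, a direct summand of $M'\otimes\St^{\otimes n}$ with $n>0$.
So it is good, and (\ref{kempf}) applies. Otherwise $i=lp$ with $l>0$, and the group is
$H^{j'}(G,M'(-l\vartheta))$ with $j'=j+lp-1\geq j+l$. It vanishes by Step 1 if $j'>c$, and by
induction if $j'\leq c$.

\emph{Step 3.} Consider the sequence $0\ra\fog\ra Q^{\oplus N}\ra\Theta_G\ra0$, where
$\fog=\mathcal{E}nd(Q)$. The exterior algebra of $Q^{\oplus N}$ is locally free over that of
$\fog$. So the bar construction gives a left resolution of $M\otimes\ext{a}\Theta_G$ whose $l$-th
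term is a sum of modules
$$
M'=M\otimes\ext{a_1}\fog\otimes\ldots\otimes\ext{a_l}\fog\otimes\ext{a_0}(Q^{\oplus N}),
$$
with $a_1,\ldots,a_l>0$ and $a_0+\ldots+a_l=a$. We have to see that $H^{j+l}(G,M')=0$. Since
$j>a\geq l$ and $\dim G=2N-4$, we may assume $l\leq N-2$.

The weights of $\ext{i}\fog$ are among $0,\pm(1,-1)$, and $\ext{a_0}(Q^{\oplus N})$ is good. Hence
$M'$ is $\St$-good, has width $\leq2c+a+l$, and $\min(M')\geq\min(M)-l\geq2-N$. If $a\geq2c$, the
width is at most $2(a+l)$, and Step 1 applies. If $a<2c$, the width is at most $6c$, and
$\min(M')\geq\min(M)-2c\geq w_0+3c\vartheta$. So Step 2 applies, with $3c$ in place of $c$.
\end{proof}

Let $Y=\Spec(\Sym\shE)$ be the total space of $\shE^\vee$. The direct image of $\Omega^i_Y$ on $S$
decomposes as $\bigoplus_{m\geq0}\Omega^i_m$ according to the weights of the scaling action. The
bundle $\Omega^i_m$ is filtered by the
\begin{equation}\label{pieces}
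\Omega^a_S\otimes\ext{b}\shE\otimes\Sym^{m-b}\shE,\qquad a+b=i.
\end{equation}

\begin{proposition}\label{nakano}
If $0<m<\rho$ or $m\geq p\rho$, then $H^j(S,\Omega^i_m)=0$ for $i+j>\dim Y$.
\end{proposition}

\begin{proof}
First let $0<m<\rho$. The bundles (\ref{pieces}) are filtered by exterior products whose factor on
$\PP^\ell$ is some $\Omega^t(mh_0)$, with $i\leq\dim S'+t+\rho$. By Bott's formula, this factor has
no higher cohomology, and has sections only if $t<mh_0$, which implies $t\leq\ell-h_0$. So a
nonzero $H^j$ forces
$$
i+j\leq2\dim S'+\ell-h_0+\rho\leq\dim S'+\ell+\rho=\dim Y.
$$

Now let $m\geq p\rho$, and set $n=m-\rho\geq(p-1)\rho$. Using $\det\shE=\omega_S^{-1}$ and
reindexing, we write the bundles (\ref{pieces}) as
$\ext{a}\Theta_S\otimes\ext{b}\shE^\vee\otimes\Sym^{n+b}\shE$, with $b\leq\rho\leq n$. We need
vanishing for $j>a+b$. Apply repeatedly the exact Koszul complexes
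$$
0\lra\ext{b}\shE^\vee\lra\ext{b-1}\shE^\vee\otimes\shE^\vee\lra\ldots\lra\Sym^b\shE^\vee\lra0.
$$
It then suffices to show that the bundles
$$
\ext{a}\Theta_S\otimes\Sym^{b_1}\shE^\vee\otimes\ldots\otimes\Sym^{b_t}\shE^\vee
\otimes\Sym^{n+b}\shE,\qquad b_1+\ldots+b_t=b,
$$
have $H^j=0$ for $j>a$. Here we may replace $\shE$ by its associated graded $E$. By Lemma
\ref{steinberg}, the product of symmetric powers is filtered by exterior products of bundles on
the factors of $S$. By the K\"unneth formula, we may treat each factor separately.

On $\PP^\ell$ we get $\O(nh_0)$. On $B_w$ we get the divisor $(nh+e)H_w+(nh-e)(H_w-D_w)$ with
$|e|\leq2n$. These are nef, and the factors are toric Fano varieties. So their products with
$\ext{a}\Theta$ have no higher cohomology, by the vanishing $H^j(\Omega^i\otimes L)=0$ for $j>0$
and $L$ ample on smooth projective toric varieties \cite{BTLM}.

On each factor $G$ we get an $\St$-good module $M$ of width $\leq p(n+2b)\leq4pn$, with
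$\min(M)\geq nh-pb\geq n(h-p)$. Since $N=\rho(h+p/2)$ and $\rho\leq n/(p-1)$, we have
$$
\min(M)-(p-2)N\geq n\Bigl(\frac{h}{p-1}-\frac{3p}{2}\Bigr)\geq n(4p^3+2p^2)\geq2p^2(2pn+1),
$$
by the choice $h=6p^4$. Hence Lemma \ref{grassmann} applies with $c=2pn$.
\end{proof}

The section $s$ is a function $f$ of weight one on $Y$. Let $\shD$ be the complex
$\bigoplus_m\Omega^\bullet_m$ on $S$ with differential $\dd+\dd f\wedge$. In characteristic zero,
the following is the comparison theorem for Dwork cohomology \cite{DMSS}.

\begin{lemma}\label{dwork}
We have $\HH^{j+2\rho}(S,\shD)\simeq H^j_\dR(X_0/k)$ for all $j$.
\end{lemma}

\begin{proof}
In a local frame of $\shE$, write $f=\sum s_it_i$, so that
$\dd f=\sum(s_i\dd t_i+t_i\dd s_i)$. This form vanishes exactly on $X_0\subset Y$. There the
$s_i,t_i$ are part of a coordinate system, and $\dd f\wedge$ is a Koszul differential. Its
cohomology in degree $i$ is $\Omega_{X_0}^{i-2\rho}\wedge\theta$, where
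$\theta=\dd s_1\wedge\dd t_1\wedge\ldots\wedge\dd s_\rho\wedge\dd t_\rho$. So the cohomology lies in
weight $\rho$, and injects into $\Omega^i_Y|_{X_0}$. The restriction $\theta|_{X_0}$ does not depend
on the frame, hence this description is global.

Let $\shD'\subset\shD$ be the sum of the weights $m<\rho$ and the kernel of $\dd f\wedge$ in weight
$\rho$. This is a subcomplex. Since $\dd\theta=0$, taking cohomology classes in weight $\rho$ defines
a map of complexes $\shD'\ra\Omega^\bullet_{X_0}[-2\rho]$. Filter the three complexes increasingly by
weight minus degree. These filtrations are bounded below and exhaustive. The graded differential is
$\dd f\wedge$ on $\shD$ and $\shD'$, and zero on the third complex. So both maps out of $\shD'$ are
quasi-isomorphisms.
\end{proof}

\begin{proposition}\label{free}
For $q=p$, the de Rham cohomology of $X_0$ vanishes in odd degrees. The modules $H^j_\cris(X_0/W)$
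are free, and so are the modules $H^j_\cris(X_0/A)$ for each local Artin $W$-algebra $A$ with residue
field $k$ and compatible divided powers on its maximal ideal.
\end{proposition}

\begin{proof}
The forms of weight $\geq m$ constitute a subcomplex $\shD_m\subset\shD$. By Proposition
\ref{nakano}, $\shD_{p\rho}$ has no hypercohomology in degrees $>\dim Y$. For $0<m<p\rho$, the
quotient $\shD_m/\shD_{m+1}$ is $\Omega^\bullet_m$ with the differential $\dd$. By the Cartier
isomorphism for $Y$, it is exact if $p\nmid m$, and has the cohomology sheaves $\Omega^i_{m/p}$ if
$p\mid m$. Since $0<m/p<\rho$, Proposition \ref{nakano} shows that it has no hypercohomology in
degrees $>\dim Y$ either. So the same holds for $\shD_1$.

Now $\shD/\shD_1=\Omega^\bullet_S$ and $\dim Y=d+2\rho$. Lemma \ref{dwork} gives
$$
H^j_\dR(X_0/k)\simeq H_\dR^{j+2\rho}(S/k)\qquad\text{for }j>d.
$$
The right hand side vanishes for odd $j$, since $S$ is a product of Grassmannians and projective
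bundles over projective spaces. As $d$ is even, Poincar\'e duality yields the vanishing in all odd
degrees. A minimal complex of free $W$-modules representing $R\Gamma_\cris(X_0/W)$ is therefore
concentrated in even degrees. Freeness follows, over $A$ by base change (\cite{BO}, Theorem 7.8).
\end{proof}

\begin{theorem}\label{murphy}
Let $k$ be algebraically closed of characteristic $p>0$. Let $\Sigma$ be a scheme of finite type over
$\FF_p$, and $R_0$ the completed local ring of $\Sigma\otimes k$ at a closed point. Then there is a
strict Calabi--Yau manifold $X_0$ over $k$, with deformation ring $R$, such that:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $X_0$ lifts to a smooth projective $W$-scheme.
\item The crystalline cohomology of $X_0$ is free in all degrees, over $W$ and over all divided power
algebras as in Proposition \ref{free}.
\item $R/pR$ is stably isomorphic to $R_0$.
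\end{enumerate}
\end{theorem}

\begin{proof}
Lift local equations for $\Sigma$ to $\ZZ$, take $\Pi$ and $z'$ from Proposition \ref{mnev}, and set
$q=p$. Lift the coordinates of $z'$ to elements $a,b$ of $W$. Together with $y_{ij}=F_{ij}(a,b)/p$
and $y'_{ij}=0$, they define a $W$-valued point of $Z$. Let $z$ be its reduction, and $X_0$ the
manifold from Proposition \ref{zero}. Then there is a map $R\ra W$. The resulting formal deformation
is projective, because $H^2(X_0,\O_{X_0})=0$. Assertion (ii) is Proposition \ref{free}. Modulo $p$,
the equations of $Z$ read $F_{ij}=0$, which gives (iii).
\end{proof}

If $R_0$ is singular, then $X_0$ is obstructed, although it satisfies every hypothesis of
\cite{Schroer}, Theorem 4.1 except $\dim(X_0)\leq p$.

\begin{example}\label{smallest}
Let $\Pi$ consist of two elements $j<i$, with $\Pi_1$ empty. Take $q=p$, and let $z$ be the origin.
Then $\rho=2p^2+2$, so $d=O(p^8)$. The deformation ring of $X_0$ is stably isomorphic to
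$W[[y]]/(py)$. So $X_0$ lifts to $W$, has free crystalline cohomology, and is unobstructed over Artin
$k$-algebras, but is obstructed over Artin $W$-algebras.
\end{example}

\begin{question}
What is the smallest dimension of an obstructed strict Calabi--Yau manifold that lifts to $W$ and has
torsion-free crystalline cohomology? By Corollary \ref{small} and Example \ref{smallest}, it lies
between $p+3$ and $O(p^8)$. Which rings occur in Theorem \ref{ci} if one does not restrict to complete
intersections?
\end{question}

\end{document}
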